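\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\wB}{\widehat B}
\newcommand{\id}{\mathrm{id}}
\newcommand{\mon}{\mathrm{mon}}

\title{Contact non-squeezing in $\R^{2n+1}$ and $S^{2n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that contact non-squeezing takes place in the standard sphere and in standard Euclidean space. View $\R^{2n}\times S^1$ as the complement of a codimension two subsphere of $S^{2n+1}$. We show that for $R\geq 1$ no contactomorphism of the whole sphere, or of $\R^{2n+1}$, maps the closure of the solid torus $B(R)\times S^1$ into its interior by a homotopy equivalence. The theorem of Eliashberg--Kim--Polterovich, Chiu and Fraser is the special case of maps equal to the identity near the subsphere. The same rigidity holds in every Darboux chart of the boundary of a Liouville manifold with stably trivial complex tangent bundle. We also obtain non-squeezing for simply connected domains, namely tubes around contact subspheres. The proofs use the equivariant cohomology of a finite-dimensional action functional. Finally, we determine exactly how much room is needed to squeeze $B(R)\times S^1$ when $R<1$, which closes a gap left open by Fraser.
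\end{abstract}

\section{Introduction}\label{sec:intro}

Gromov \cite{gromov} showed that a symplectic ball has a width which no symplectic embedding can reduce. The standard contact $\R^{2n+1}$ seems to have nothing of the kind, because contact dilations shrink every bounded set. Eliashberg--Kim--Polterovich \cite{ekp} found rigidity after changing the ambient manifold to $V=\R^{2n}\times S^1$, with contact form $dt+\lambda$. Here $S^1=\R/\Z$ and $\lambda=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$. Let $\wB(R)=\{\pi|z|^2<R\}\times S^1$. We say that a contactomorphism $\psi$ \emph{squeezes} $U_1$ into $U_2$ if $\psi(\overline{U_1})\subset U_2$. All contact maps in this paper preserve coorientations.

\begin{thm}[Eliashberg--Kim--Polterovich \cite{ekp}, Chiu \cite{chiu}, Fraser \cite{fraser}]\label{thm:known}
If $R\geq1$, no compactly supported contactomorphism of $V$ squeezes $\wB(R)$ into itself. If $R<1$ and $n\geq2$, such a contactomorphism exists.
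\end{thm}

The proofs of the first statement, including those by generating functions \cite{sandon,fsz}, rely on the circle factor of $V$ and on a large ball containing the support. In $\R^{2n+1}$ and $S^{2n+1}$ the squeezing problem has been regarded as trivial; see \cite[Section 2]{survey}. We show that it is not, once one asks that a solid torus be pushed \emph{towards its core}.

Regard $S^{2n+1}$ as the space of rays in $\C\times\C^n$, with contact structure $\ker\lambda$. The map $(z,t)\mapsto[e^{2\pi it}/\sqrt\pi,z]$ identifies $V$ with $\{z_0\neq0\}$, and then
$$\wB(R)=\{|z|^2<R\,|z_0|^2\}.$$
Deleting a point of $\{z_0=0\}$ gives contact inclusions $V\subset\R^{2n+1}\subset S^{2n+1}$. A squeezing of one solid torus into another has a \emph{degree}, its effect on $H_1\cong\Z$. Squeezings by a strong dilation have degree $0$. Those by compactly supported contactomorphisms of $V$ have degree $1$, and they extend to the sphere by the identity. Our main result therefore contains the first statement of Theorem~\ref{thm:known}.

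\begin{thm}\label{thm:main}
Let $R\geq1$. No contactomorphism of $S^{2n+1}$ or of $\R^{2n+1}$ squeezes $\wB(R)$ into itself with degree $\pm1$.
\end{thm}

By Theorem~\ref{thm:known}, the bound on $R$ is sharp for $n\geq 2$. It is essential that the maps are globally defined, since $\wB(R)$ has degree one contact embeddings into every $\wB(R')$ \cite[Proposition 1.24]{ekp}.

We prove a stronger statement. Call $(Y^{2n+1},\ker\alpha)$ \emph{stably Euclidean} if, for some $j\geq1$, every relatively compact open subset of $(Y\times\C^j,\ker(\alpha+\lambda))$ has a contact embedding into $\R^{2n+2j+1}$. Besides $\R^{2n+1}$ and $S^{2n+1}$, examples include all Brieskorn manifolds and the unit cotangent bundles of closed stably parallelizable manifolds (Lemma~\ref{lem:examples}). A \emph{Darboux chart} is a contact embedding $\R^{2n+1}\to Y$. Every non-empty open set contains one \cite{cks}. Put $\widehat E(R_1,\dots,R_n)=\{\sum\pi|z_i|^2/R_i<1\}\times S^1$.

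\begin{thm}\label{thm:strong}
Let $Y$ be stably Euclidean, and regard $V$ as a subset of $Y$ by means of a Darboux chart. Suppose that all $R_i\geq1$ and that a contactomorphism of $Y$ squeezes $\widehat E(R_1,\dots,R_n)$ into $\widehat E(R'_1,\dots,R'_n)$ with degree $1$. Then all $R_i'>1$, and
$$\sum_i\frac1{R_i'}<\sum_i\frac1{R_i}.$$
\end{thm}

Non-squeezing does not even require a fundamental group in the domain. For $(z',z'')\in\C^p\times\C^q$ consider the tube
$$U_{p,q}(R)=\{|z''|^2<R\,|z'|^2\}\subset S^{2(p+q)-1}$$
around the contact subsphere $S^{2p-1}$. Degree is now measured on $H_{2p-1}\cong\Z$.

\begin{thm}\label{thm:tubes}
Let $1\leq p\leq q$.
\begin{enumerate}
\item[(a)] If $1\leq R\leq q/p$, every contactomorphism of the sphere which squeezes $U_{p,q}(R)$ into itself does so with degree $0$.
\item[(b)] If $R<1$ and $p<q$, then $U_{p,q}(R)$ can be squeezed with degree $1$ into $U_{p,q}(R')$ for every $R'>0$.
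\end{enumerate}
\end{thm}

In Section~\ref{sec:room} we also settle the question of squeezing room raised in \cite[Section 4]{fraser}. For $n\geq2$, the domain $\wB(R_1)$ can be squeezed into itself within $\wB(R_3)$ if and only if an integer lies strictly between $1/R_3$ and $1/R_1$ (Theorem~\ref{thm:room}).

In dimension three, rigidity of solid tori goes back to Eliashberg's shape invariant \cite{shape}. In higher dimensions we know of no earlier obstruction to pushing a smoothly bounded domain of $\R^{2n+1}$ into itself by a contactomorphism inducing a homotopy equivalence. Uljarevi\'c \cite{selective} and Arlove \cite{arlove} proved non-squeezing in other closed manifolds, such as Ustilovsky spheres and lens spaces. A degree condition was used by Dimitroglou Rizell--Sullivan \cite{drs}, who obstruct squeezing a Legendrian into a neighbourhood of a loose one. Hyperboloids appear in the work of Cieliebak--Eliashberg--Polterovich \cite{cep} on contactomorphisms supported away from a subsphere. For contact capacities of domains in $V$, see \cite{sandon,zhang}.

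Our method combines homogeneous action functionals, in the spirit of Givental \cite{givental} and Ekeland--Hofer \cite{eh}, with Hamiltonians that are large only over a given domain, as in \cite{selective}. The idea of working modulo a large prime is due to Tamarkin, Chiu \cite{chiu} and Fraser \cite{fraser}. The new ingredients are the torsion exponent of a class carried by the core (Proposition~\ref{prop:kernel}) and a way of adding variables to a squeezing (Lemma~\ref{lem:shear}).

\begin{rem}\label{rem:open}
{\rm All the domains we squeeze have compact closure. A squeezing therefore remains one, of the same degree, when the parameters of the source and the target are slightly perturbed.}
\end{rem}

\begin{rem}\label{rem:coarse}
{\rm It is asked in \cite{fraser,fsz,survey} whether squeezing by a compactly supported contactomorphism $\psi$ of $V$ is more general than squeezing by a compactly supported isotopy. For bounded domains it is not. Let $\psi_s$ be the conjugate of $\psi$ by the contact lift of a translation of $\R^{2n}$ of length $s$. Then $\psi\psi_s^{-1}$ is an isotopy starting at the identity, and for large $s$ it agrees with $\psi$ on any given bounded set.}
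\end{rem}

\tableofcontents

\section{Squeezing vs.\ stabilized squeezing}\label{sec:stab}

We deduce our non-squeezing results from a single statement about quadratic forms. On $\C^N$ put $\rho_i=\pi|z_i|^2$, $\theta_i=\arg(z_i)/2\pi$ and $\rho=\sum\rho_i$, so that $\lambda=\sum\rho_i\,d\theta_i$. A contact embedding between open subsets of $S^{2N-1}$ lifts uniquely to a map of cones which preserves $\lambda$ and commutes with positive dilations. We use the same letter for both maps. We need two standard facts.
\begin{itemize}
\item[(D)] Any two contact embeddings of a standard closed ball of $\R^{2N-1}$ into $S^{2N-1}$ differ by an ambient contact isotopy \cite[Theorem 2.6.7]{geiges}. Using dilations, every compact subset of $\R^{2N-1}$ lies in such a ball.
\item[(E)] On any compact set, an isotopy of codimension zero contact embeddings is induced by an ambient contact isotopy supported near its trace. One simply cuts off the contact Hamiltonian.
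\end{itemize}

Let $N=p+q$ with $p,q\geq1$. A \emph{form of type $(p,q)$} is a function
$$Q=\sum_{i\leq p}a_i\rho_i-\sum_{i>p}a_i\rho_i,\qquad a_i>0 .$$
The domain $U(Q)=\{Q>0\}\subset S^{2N-1}$ and its closure deformation retract onto the core $S^{2p-1}$, so squeezings between such domains have a degree. Put
$$a_+=\max_{i\leq p}a_i,\qquad a_-=\max_{i>p}a_i,\qquad
\delta(Q)=\frac1{a_+}\max\Big(0,\ \sum_{i>p}a_i-\sum_{i\leq p}a_i\Big).$$

\begin{thm}\label{thm:forms}
Let $Q,Q'$ be forms of type $(p,q)$, with $a_+\geq a_-$. If a contactomorphism of $S^{2N-1}$ squeezes $U(Q)$ into $U(Q')$ with non-zero degree, then $a_+'>a_-'$ and $\delta(Q')\leq\delta(Q)$.
\end{thm}

This is proved in Section~\ref{sec:theory}. For $\wB(R)$ one has $\delta=\max(0,n/R-1)$, which carries no information when $R>n$. We overcome this by adding variables.

For a contact manifold $Y$ with symplectization $SY$, the manifold $Y\times\C^j$ is the quotient of $SY\times\C^j$ by the Liouville flow. Hence a contact embedding $f$ induces, functorially, a contact embedding $f\times\id$ of these products. Note that $S^{2n+1}\times\C^j$ is the proper open subset $\{z\neq0\}$ of the sphere of $\C^{n+1}_z\times\C^j_w$, and that $\R^{2n+1}\times\C^j$ is the standard $\R^{2n+2j+1}$. Thus $S^{2n+1}$ and $\R^{2n+1}$ are stably Euclidean.

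\begin{lem}\label{lem:examples}
Let $(W,\lambda_W)$ be the completion of a Liouville domain whose tangent bundle is stably trivial as a complex bundle. Then its contact boundary $Y$ is stably Euclidean.
\end{lem}

\begin{proof}
On a compact Liouville domain $W_0\subset W$ write $\lambda_W=\sum_{i=1}^m x_i\,dy_i$, where the functions $y_i$ define an embedding. Then $(x,y)$ is an exact symplectic embedding $W_0\to\C^m$. After increasing $m$, its symplectic normal bundle is trivial, of complex rank $j$ say. The symplectic neighbourhood theorem gives an exact embedding into $\C^m$ of the product of $\mathrm{Int}\,W_0$ with a small ball in $\C^j$. The backward Liouville flow moves any compact subset of $W\times\C^j$ into this product. It rescales the Liouville form by a constant, which we undo by dilating $\C^m$. So every relatively compact open subset of $W\times\C^j$ embeds exactly in $\C^m$, and every such subset of the contactization $W\times\C^j\times\R$ embeds in $\R^{2m+1}$.

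Now let $(w,x+iy)$ be coordinates on $\C^{j}\times\C$, and let $c>0$. Flowing along the Reeb field of $\alpha$ for time $-(xy/2+cy)$ identifies the contact form of $Y\times\C^{j+1}$ with $\alpha+\lambda(w)+(x+c)\,dy$. Where $x>-c$, this is a positive multiple of
$$\frac{\alpha}{x+c}+\lambda\Big(\frac{w}{\sqrt{x+c}}\Big)+dy .$$
So $\{x>-c\}$ is contactomorphic to $SY\times\C^j\times\R\subset W\times\C^j\times\R$. These sets exhaust $Y\times\C^{j+1}$.
\end{proof}

Assume now the hypotheses of Theorem~\ref{thm:strong}. Let $\iota$ be the chart, $\psi$ the contactomorphism, and $j$ as in the definition of stably Euclidean. The two domains are $U(Q)$ and $U(Q')$ for
$$Q=\rho_0-\sum\rho_i/R_i,\qquad Q'=\rho_0-\sum\rho_i/R_i' .$$
The map $f=\iota^{-1}\psi\iota$ embeds a slightly larger open tube $\widetilde U\supset\overline{U(Q)}$ into $U(Q')$.

\begin{lem}\label{lem:transport}
On any compact set $K\subset\widetilde U\times\C^j$, the map $f\times\id$ agrees with a contactomorphism of $S^{2n+2j+1}$.
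\end{lem}

\begin{proof}
Take a standard ball $\mathbb B\subset\R^{2n+1}\times\C^j$ containing $K$ and $(f\times\id)(K)$. Let $e$ be a contact embedding into $S^{2n+2j+1}$ of an open subset of $Y\times\C^j$ containing $(\iota\times\id)(\mathbb B)$ and $(\psi\iota\times\id)(\mathbb B)$. By (D) there are contactomorphisms $\Psi_0,\Psi_1$ of the sphere which agree on $\mathbb B$ with $e\circ(\iota\times\id)$ and $e\circ(\psi\iota\times\id)$ respectively. Then $\Psi_0^{-1}\Psi_1=f\times\id$ on $K$.
\end{proof}

\begin{lem}\label{lem:shear}
For every $b\in(0,1)$, a contactomorphism of $S^{2n+2j+1}$ squeezes $U(Q-\pi|w|^2)$ into $U(Q'-b\pi|w|^2)$ with degree $1$.
\end{lem}

\begin{proof}
Because $f$ has degree one, $\theta_0\circ f-\theta_0:\widetilde U\to\R/\Z$ lifts to a real function $g$. We regard $g$ as a dilation invariant function on the cone over $\widetilde U$. Let $\tau_c$ be the map which adds $c$ to $\rho_0$ and fixes $\theta_0,z_1,\dots,z_n$. For $0\leq\beta\leq b$ define
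$$\Phi_\beta(z,w)=\big(\tau_c(f(y)),\ e^{-2\pi i\beta g(y)}w\big),\qquad\text{where } c=\beta\pi|w|^2,\quad y=\tau_{-c}(z).$$
Let $K$ be the closure of $U(Q-\pi|w|^2)$. On the cone over $K$ we have $\rho_0>0$ and $\rho_0\geq Q(z)\geq\pi|w|^2$. Therefore $\rho_0-c>0$ and $Q(y)=Q(z)-c\geq0$. So all the $\Phi_\beta$ are defined and smooth on the cone over a fixed neighbourhood of $K$. They commute with dilations. They are injective, since from the image one recovers in turn $|w|$, $c$, $f(y)$, $y$, $z$ and $w$.

Applying $\tau_c$ adds $c\,d\theta_0$ to $\lambda$, also when $c$ is variable. So the first component of $\Phi_\beta$ pulls $\lambda$ back to
$$\lambda(z)-c\,d\theta_0+c\,\big(d\theta_0+d(g(y))\big)=\lambda(z)+c\,d(g(y)).$$
The second component pulls it back to $\lambda(w)-c\,d(g(y))$. Hence $\Phi_\beta$ is an isotopy of contact embeddings, starting at $\Phi_0=f\times\id$. By Lemma~\ref{lem:transport} and (E), $\Phi_b$ agrees on $K$ with a contactomorphism of the sphere.

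Finally, the value of $Q'-b\pi|w|^2$ at $\Phi_b(z,w)$ is $Q'(f(y))>0$. The degree is $1$ because $\Phi_b=f$ on $\{w=0\}$.
\end{proof}

\begin{cor}
Theorem~\ref{thm:forms} implies Theorems~\ref{thm:main}, \ref{thm:strong} and \ref{thm:tubes}(a).
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:forms} to the squeezing of Lemma~\ref{lem:shear}, whose source has $a_+=a_-=1$. We find that all $R_i'>1$ and that
$$\sum1/R_i'+jb-1\leq\sum1/R_i+j-1 .$$
Letting $b\to1$ gives $\sum1/R_i'\leq\sum1/R_i$. The inequality is strict by Remark~\ref{rem:open}. This proves Theorem~\ref{thm:strong}. Theorem~\ref{thm:main} follows, since the square of a self-squeezing of degree $-1$ has degree $1$.

The form defining $U_{p,q}(R)$ has $a_i=1$ for $i\leq p$ and $a_i=1/R$ for $i>p$. For $1\leq R\leq q/p$ it satisfies $a_+\geq a_-$ and $\delta=q/R-p$. A squeezing into itself is also a squeezing into some $U_{p,q}(R')$ with $R'<R$, for which $\delta$ is larger. So its degree is zero.
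\end{proof}

\section{Equivariant cohomology $\HH^*(-)$ of homogeneous Hamiltonians}\label{sec:theory}

From now on a \emph{Hamiltonian} is a function $H:\C^N\to\R$, smooth away from $0$, with $H(cz)=c^2H(z)$ for $c>0$. It is $C^1$ with Lipschitz gradient. An \emph{orbit} of $H$ is a non-zero $1$-periodic solution of $\dot z=i\nabla H(z)$. A contactomorphism $\psi$ of $S^{2N-1}$ maps the orbits of $H$ bijectively to those of $H\circ\psi^{-1}$.

\smallskip
{\bf Action functionals.}
Let $\E$ be the space of loops $z(t)=\sum_{|m|\leq M}z^{(m)}e^{2\pi imt}$ in $\C^N$, with the $L^2$ norm. Let $D$ be its closed unit ball and $\Sigma=\partial D$. The function
$$A_H(z)=\pi\sum_m m|z^{(m)}|^2-\int_0^1H(z(t))\,dt$$
is $C^1$, and it is invariant under the action of $S^1$ by time shift. Its critical points are the solutions of $\dot z=i\Pi\nabla H(z)$, where $\Pi$ is the orthogonal projection to $\E$. Call an invariant $C^1$ function on $\Sigma$ \emph{regular} if $0$ is a regular value. By Euler's identity, the critical points of $A_H|_\Sigma$ at level $0$ are exactly the critical points of $A_H$ which lie in $\Sigma$.

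\begin{lem}\label{lem:compact}
Let $\{H_\sigma\}$ be a compact smooth family of Hamiltonians. Let $O$ be a $C^0$-open set of loops containing all their orbits of norm one. For large $M$, all critical points of the $A_{H_\sigma}$ in $\Sigma$ lie in $O$. In particular, if no $H_\sigma$ has an orbit then all $A_{H_\sigma}$ are regular for large $M$.
\end{lem}

\begin{proof}
Otherwise there are $M_\nu\to\infty$, $\sigma_\nu\to\sigma$ and corresponding critical points $z_\nu\notin O$ of norm one. The equation bounds $\|\dot z_\nu\|_{L^2}$, so a subsequence converges uniformly to a loop $z\notin O$ of norm one. Each Fourier coefficient of the equation passes to the limit. So $z$ is an orbit of $H_\sigma$, a contradiction.
\end{proof}

Each argument below involves finitely many such families. We fix one $M$ large enough for all of them, and never need to compare different values of $M$.

\smallskip
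{\bf Monotonicity morphisms.}
For an invariant continuous function $A$ on $\Sigma$, define the Borel cohomology group
$$\HH^*(A)=H^*_{S^1}\big(D,\{A>0\}\big),\qquad \{A>0\}\subset\Sigma,$$
and write $\HH^*(H)=\HH^*(A_H)$. The coefficient ring is $\Z$, or the field $\Z_k$ for a prime $k$. These groups are modules over the polynomial ring on $u\in H^2(BS^1)$. If $A\geq A'$, restriction gives a module map $\mon:\HH^*(A)\to\HH^*(A')$. In particular, $H\leq H'$ gives $\mon:\HH^*(H)\to\HH^*(H')$.

\smallskip
{\bf Continuation.}

\begin{lem}\label{lem:cont}
A $C^1$ family $A_\sigma$, $\sigma\in[0,1]$, of regular functions induces an isomorphism $\HH^*(A_0)\cong\HH^*(A_1)$. For two such families with $A_\sigma\geq A_\sigma'$, these isomorphisms commute with $\mon$. If $A_\sigma$ is non-increasing in $\sigma$, the isomorphism equals $\mon$.
\end{lem}

\begin{proof}
Regard $A$ as a function on $[0,1]\times\Sigma$. By smoothing and averaging its gradient along $\Sigma$, we get a smooth invariant vector field $X$, tangent to $\Sigma$, with $dA(X)>0$ on $\{A=0\}$. For large $c$, the forward flows of $\pm\partial_\sigma+cX$ preserve $\{A>0\}$. They give equivariant deformation retractions of this set onto its two end slices. So restriction from $H^*_{S^1}([0,1]\times D,\{A>0\})$ to either end is an isomorphism. These restrictions commute with $\mon$. For the last claim, compare $A_\sigma$ with the constant family $A_0$.
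\end{proof}

The fixed points of $S^1$ are the constant loops, on which $A_H=-H$. Restriction to them gives a map
$$\mathrm{res}:\HH^*(H)\to H^*\big(D^{2N},\{H<0\}\cap S^{2N-1}\big)[u]$$
which commutes with $\mon$. Equivariant retractions restrict to fixed sets. So if $\psi_\sigma$ is a contact isotopy starting at the identity, $\mathrm{res}$ intertwines continuation along $H\circ\psi_\sigma^{-1}$ with the isomorphism induced by $\psi_1$.

\smallskip
{\bf Quadratic Hamiltonians.}
Call a form $Q$ \emph{generic} if $a_i/a_{i'}$ is irrational whenever $i\neq i'$. Define the sets of \emph{walls}
$$\WW_+=\{m/a_i: m\geq1,\ i\leq p\},\qquad\WW_-=\{m/a_i: m\geq1,\ i>p\},$$
where $m$ runs over integers. For generic $Q$, a wall determines its pair $(m,i)$. The quadratic form $A_{sQ}$ is diagonal. On the complex line spanned by the $m$-th Fourier mode of $z_i$, its coefficient is $\pi(m-sa_i)$ if $i\leq p$ and $\pi(m+sa_i)$ if $i>p$. We always take $M>s\max a_i$.

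Let $s>0$ not be a wall, and let $\E_s^+$ be the sum of the lines with positive coefficient. Then $\{A_{sQ}>0\}$ retracts equivariantly onto the unit sphere of $\E_s^+$. So $\HH^*(sQ)$ is a free module of rank one, generated by the Thom class $\vartheta_s$ of $\E_s^+$. We record three facts.
\begin{itemize}
\item[(Q1)] Below the first wall, $\E_s^+$ is the sum of all modes $m\geq1$ and of the constant loops in $0\times\C^q$.
\item[(Q2)] As $s$ increases through $m/a_i$, the space $\E_s^+$ loses a line of weight $m$ if $i\leq p$. It gains a line of weight $-m$ if $i>p$.
\item[(Q3)] On restriction to the complement of a line of weight $\pm m$, the Thom class becomes $\pm mu$ times the Thom class of that complement.
\end{itemize}

\subsection{Results for $U(Q)$: application to non-squeezing}\label{sec:results}

Let $Q$ be generic. Choose $\epsilon>0$ below all walls, and $T>\epsilon$ which is not a wall. For $0<\eta<\frac13\min a_i$, choose a smooth convex function $\gamma$ with $\gamma(x)=\max(x,0)$ for $|x|\geq\eta$. Put $\chi=\rho\,\gamma(Q/\rho)$, so that $\chi\geq\max(Q,0)$. Define
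$$h_{r,s}=s\chi-r(\chi-Q),\qquad (r,s)\in[\epsilon,T]^2 .$$
This Hamiltonian equals $sQ$ on $\{Q\geq\eta\rho\}$ and $rQ$ on $\{Q\leq-\eta\rho\}$. It is non-increasing in $r$ and non-decreasing in $s$, and $h_{s,s}=sQ$. In particular $h_{r,s}\geq\max(rQ,sQ)$ for $r\leq s$. Finally, put
$$\mu(s)=\sum_{i>p}\lfloor sa_i\rfloor-\sum_{i\leq p}\lfloor sa_i\rfloor,\qquad
\nu_k(Q)=\begin{cases}\max\{\mu(s):0<s<k/a_+\}&\text{if }a_+>a_-,\\ \infty&\text{if }a_+<a_-.\end{cases}$$

\begin{prop}\label{prop:kernel}
Let $k$ be prime and $T>k/\max a_i$, and use coefficients $\Z_k$. Take $\eta$ sufficiently small and then $M$ sufficiently large. Then $h_{r,s}$ has no orbits, and $A_{h_{r,s}}$ is regular, whenever $r\notin\WW_-$ and $s\notin\WW_+$. Moreover, $u^\ell\vartheta_\epsilon$ lies in the kernel of
$$\mon:\HH^*(\epsilon Q)\to\HH^*(h_{\epsilon,T})$$
if and only if $\ell\geq\nu_k(Q)$.
\end{prop}

The point is that the answer does not depend on $\epsilon$ or $T$. These are the quantities which a contactomorphism distorts. We prove the proposition in Section~\ref{sec:comp}.

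\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Let $\psi$ be the squeezing and $d\neq0$ its degree. By Remark~\ref{rem:open} and the continuity of $\delta$, it suffices to treat generic $Q,Q'$ with $a_+>a_-$. (If $a'_+=a'_-$, we may perturb $Q'$ so that $a'_+<a'_-$, which will be excluded.) Since $\overline{U(Q)}$ misses a point, (D) allows us to assume that $\psi$ is the end of a contact isotopy $\psi_\sigma$ starting at the identity. Fix a prime $k$ not dividing $d$.

We use the following consequence of the compactness of $S^{2N-1}$. If a Hamiltonian $K$ is negative on $\{Q'\leq0\}\setminus 0$, then $K\leq\max(rQ',sQ')$ for all small $r>0$ and all large $s$. Make the following choices in order.
\begin{enumerate}
\item Choose $C>1$ with $Q\circ\psi^{-1}\leq\max(Q'/C,CQ')$.
\item Choose $\epsilon$ so that $\epsilon$ is below all walls of $Q$ and $C\epsilon$ is below all walls of $Q'$. Choose $T>k/a_+$ which is not a wall of $Q$.
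\item Choose $\eta$ as in Proposition~\ref{prop:kernel}, and so small that $\psi$ maps $\{Q\geq-\eta\rho\}\setminus0$ into $\{Q'>0\}$. Then $h_{\epsilon,T}\circ\psi^{-1}$ is negative on $\{Q'\leq0\}\setminus0$.
\item Choose $\epsilon'\leq\epsilon/C$, and $T'>\max(C\epsilon,k/\max a_i')$ not a wall of $Q'$, so that $h_{\epsilon,T}\circ\psi^{-1}\leq\max(\epsilon'Q',T'Q')$. Let $h'_{r,s}$ be a family as in Proposition~\ref{prop:kernel} for $Q',\epsilon',T'$.
\item Choose $M$ large enough for both applications of the proposition, and for the families $\epsilon Q\circ\psi_\sigma^{-1}$ and $h_{\epsilon,T}\circ\psi_\sigma^{-1}$, which have no orbits.
\end{enumerate}
Lemma~\ref{lem:cont} gives a commutative diagram
$$\begin{CD}
\HH^*(\epsilon Q)@>\cong>>\HH^*(\epsilon Q\circ\psi^{-1})@>\mon>>\HH^*(h'_{\epsilon',C\epsilon})\\
@V\mon VV@V\mon VV@VV\mon V\\
\HH^*(h_{\epsilon,T})@>\cong>>\HH^*(h_{\epsilon,T}\circ\psi^{-1})@>\mon>>\HH^*(h'_{\epsilon',T'}).
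\end{CD}$$
There are no walls of $Q'$ in $[\epsilon',C\epsilon]$, so $\mon$ identifies $\HH^*(\epsilon'Q')$ with the upper right group.

We claim that the top row sends $\vartheta_\epsilon$ to $\pm d\,\vartheta'_{\epsilon'}$. Work first over $\Z$. By (Q1) the two Thom classes have the same degree, so the image is $d'\vartheta'_{\epsilon'}$ for some integer $d'$. Also by (Q1), $\mathrm{res}$ sends each of them to $(M!)^Nu^{MN}$ times a generator of the relevant group $H^{2q}\cong\Z$. Hence $d'$ is, up to sign, the degree on $H_{2q-1}$ of
$$\psi^{-1}:\{Q'<0\}\to\{Q<0\}.$$
This degree is the linking number of $S^{2p-1}$ with $\psi^{-1}(S^{2q-1})$. It equals the linking number of $\psi(S^{2p-1})$ with $S^{2q-1}$, which is $\pm d$. The claim over $\Z_k$ follows by reduction.

Now use coefficients $\Z_k$, and put $\ell=\nu_k(Q)$. The class $u^\ell\vartheta_\epsilon$ dies under the left vertical map. Since $d$ is invertible, $u^\ell\vartheta'_{\epsilon'}$ dies under the right one. Proposition~\ref{prop:kernel} gives $\nu_k(Q')\leq\nu_k(Q)<\infty$, and so $a'_+>a'_-$. Removing the integer parts from $\mu$ shows that $|\nu_k(Q)-k\delta(Q)|\leq N$, and likewise for $Q'$. Letting $k\to\infty$ gives $\delta(Q')\leq\delta(Q)$.
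\end{proof}

\subsection{Computations for $U(Q)$}\label{sec:comp}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
Write $A_{r,s}=A_{h_{r,s}}$ and $\HH(r,s)=\HH^*(h_{r,s})$. We (I) locate the critical points, (II) prove a Mayer--Vietoris property, and (III) compute the kernel one wall at a time.

\medskip
(I) The Hamiltonian $h=h_{r,s}$ is a function of the $\rho_i$, so its time-one map multiplies $z_i$ by $\exp(2\pi\sqrt{-1}\,\partial h/\partial\rho_i)$. With $x=Q/\rho$ we have
$$\frac{\partial h}{\partial\rho_i}=\pm a_i\big(r+(s-r)\gamma'(x)\big)+(s-r)\big(\gamma(x)-x\gamma'(x)\big).$$
By convexity, $0\leq\gamma'\leq1$ and $0\leq\gamma-x\gamma'\leq\gamma(0)\leq\eta$. So $\partial h/\partial\rho_i$ lies within $T\eta$ of $\pm ca_i$, for a number $c\in[\epsilon,T]$ independent of $i$.

For $i\neq i'$, the compact segment $\{(ca_i,ca_{i'}):c\in[\epsilon,T]\}$ misses $\Z^2$, because $Q$ is generic. For small $\eta$, therefore, at most one of the partial derivatives is an integer, and every orbit lies in a coordinate axis. Near the $i$-th axis, $h=sQ$ if $i\leq p$ and $h=rQ$ if $i>p$. So orbits occur only if $s\in\WW_+$ or $r\in\WW_-$.

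Let $O_\pm\subset\Sigma$ be the set of loops contained in the open cone $\{\pm Q>\eta\rho\}$. These two sets are open, invariant and disjoint. By Lemma~\ref{lem:compact}, for large $M$ all critical points of all the $A_{r,s}$ in $\Sigma$ lie in $O_+\cup O_-$. On these sets the critical point equation is linear and $\Pi$ can be omitted, so its solutions are orbits. This proves the first assertion.

\medskip
(II) Let $r_0\leq r_1$ lie outside $\WW_-$, and let $s_0\leq s_1$ lie outside $\WW_+$. We claim that the square of monotonicity maps
\begin{equation}\label{eq:square}
\begin{CD}
\HH(r_1,s_0)@>>>\HH(r_1,s_1)\\
@VVV@VVV\\
\HH(r_0,s_0)@>>>\HH(r_0,s_1)
\end{CD}
\end{equation}
is \emph{exact}. By this we mean that classes in $\HH(r_0,s_0)$ and $\HH(r_1,s_1)$ with the same image come from a common class in $\HH(r_1,s_0)$. (This is an elementary counterpart of the Mayer--Vietoris property for commuting Hamiltonians in \cite{varolgunes}.) The juxtaposition of two exact squares is exact. Subdividing along lines which are not walls, we see that it suffices to treat rectangles in a small neighbourhood of an arbitrary point $(r_*,s_*)\in[\epsilon,T]^2$.

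Put $A_*=A_{r_*,s_*}$. Then
$$A_{r,s}=A_*+(r-r_*)B_--(s-s_*)B_+,$$
where $B_+=\int_0^1\chi(z)\,dt$ and $B_-=\int_0^1(\chi-Q)(z)\,dt$. Both are non-negative, and $B_\mp$ vanishes on $O_\pm$. The critical points of $A_*|_\Sigma$ at level $0$ form a compact set $Z\subset O_+\cup O_-$. Choose smooth invariant functions $\kappa_\pm:\Sigma\to[0,1]$, supported in $O_\pm$ and equal to $1$ near $Z\cap O_\pm$. Deform $A_{r,s}$ by replacing $B_\pm$ with $(1-\sigma+\sigma\kappa_\pm)B_\pm$, for $\sigma\in[0,1]$.

This changes nothing on a fixed open neighbourhood of $Z$. Outside that neighbourhood, $|A_*|+|d(A_*|_\Sigma)|$ has a positive lower bound. So if the rectangle is close enough to $(r_*,s_*)$, the four corner functions remain regular throughout the deformation. The inequalities between them also persist. By Lemma~\ref{lem:cont} we may compute \eqref{eq:square} at $\sigma=1$.

At $\sigma=1$ the two perturbation terms have disjoint supports. Hence the open sets $P_{r,s}=\{A_{r,s}>0\}$ satisfy
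$$P_{r_1,s_0}=P_{r_0,s_0}\cup P_{r_1,s_1},\qquad P_{r_0,s_1}=P_{r_0,s_0}\cap P_{r_1,s_1}.$$
Exactness now follows from the relative Mayer--Vietoris sequence.

\medskip
(III) For $s\in[\epsilon,T]$ not a wall, let $\mathcal K_s$ be the kernel of $\HH(s,s)\to\HH(s,T)$. It is a graded submodule of $\Z_k[u]\vartheta_s$. So it is generated by $u^{e(s)}\vartheta_s$ for some $e(s)\in\{0,1,\dots,\infty\}$, where $u^\infty=0$. We must show that $e(\epsilon)=\nu_k(Q)$.

Let $r<s$ be two such values, separated by a single wall $m/a_i$. Consider
$$G=s\sum_{l\leq p}a_l\rho_l-r\sum_{l>p}a_l\rho_l .$$
We have $h_{r,s}\leq G$, because $\chi\leq\sum_{l\leq p}a_l\rho_l$. This last inequality is clear where $|Q|\geq\eta\rho$. Elsewhere,
$$\chi\leq\eta\rho\leq\tfrac12(\min a_l-\eta)\rho\leq\tfrac12\Big(\sum_l a_l\rho_l+Q\Big)=\sum_{l\leq p}a_l\rho_l .$$
Thus $rQ,sQ\leq h_{r,s}\leq G$. The positive space of $A_G$ is the smaller of $\E_r^+$ and $\E_s^+$.

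\emph{Case $i\leq p$.} The interval $[r,s]$ misses $\WW_-$. By Lemma~\ref{lem:cont}, the maps $\HH(s,s)\to\HH(r,s)$ and $\HH(s,T)\to\HH(r,T)$ are isomorphisms. So $\mathcal K_r$ is the preimage of $\mathcal K_s$ under
$$\HH(r,r)\to\HH(r,s)\cong\HH(s,s).$$
Composing with the isomorphism $\HH(s,s)\to\HH^*(G)$ and using (Q2) and (Q3), we see that this map sends $\vartheta_r$ to $\pm mu\,\vartheta_s$. Therefore
\begin{equation}\label{eq:plus}
e(r)=\max(e(s)-1,0)\ \text{ if }k\nmid m,\qquad e(r)=0\ \text{ if }k\mid m .
\end{equation}

\emph{Case $i>p$.} Now $\HH(r,r)\to\HH(r,s)$ is an isomorphism. In the same way, the map
$$\HH(s,s)\to\HH(r,s)\cong\HH(r,r)$$
sends $\vartheta_s$ to $\pm mu\,\vartheta_r$. It maps $\mathcal K_s$ into $\mathcal K_r$ by the commutativity of \eqref{eq:square} for the rectangle $[r,s]\times[s,T]$, and onto $\mathcal K_r$ by its exactness. Therefore
\begin{equation}\label{eq:minus}
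e(r)=e(s)+1\ \text{ if }k\nmid m,\qquad e(r)=\infty\ \text{ if }k\mid m .
\end{equation}

The first wall with $k\mid m$ is $k/\max a_i$, which is less than $T$. Across each earlier wall we have $\mu(s)=\mu(r)-1$ in the first case and $\mu(s)=\mu(r)+1$ in the second. So for these walls both \eqref{eq:plus} and \eqref{eq:minus} read
$$e(r)+\mu(r)=\max\big(e(s)+\mu(s),\ \mu(r)\big).$$
If $a_+<a_-$, then $e=\infty$ just below $k/a_-$, and hence $e(\epsilon)=\infty$. If $a_+>a_-$, then $e=0$ just below $k/a_+$. Since $\mu(\epsilon)=0$, the recursion gives $e(\epsilon)=\max\{\mu(s):0<s<k/a_+\}$. In both cases $e(\epsilon)=\nu_k(Q)$.
\end{proof}

\section{Small scale: squeezing and squeezing room}\label{sec:room}

We turn to constructions. The first shows that the lower bound in Theorem~\ref{thm:tubes}(a) is sharp for $p<q$.

\begin{proof}[Proof of Theorem~\ref{thm:tubes}(b)]
Write $z''=(v,v')\in\C^p\times\C^{q-p}$. The linear maps
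$$g_s(z',v,v')=(z'\cosh s+\bar v\sinh s,\ v\cosh s+\bar z'\sinh s,\ v')$$
preserve $\lambda$. As $s\to\infty$, the point $2e^{-s}g_s(z',v,v')$ tends to $(\zeta,\bar\zeta,0)$ with $\zeta=z'+\bar v$. On the closure of $U_{p,q}(R)$ we have $|v|<|z'|$. So $\zeta$ is non-zero there, and is homotopic to $z'$ through non-vanishing maps. Thus $g_s$ moves this closure, with degree one, into any prescribed neighbourhood of the isotropic sphere $L=\{[\zeta,\bar\zeta,0]\}$.

The sphere $L$ is subcritical because $p<q$. By Gromov's $h$-principle for subcritical isotropic embeddings \cite[Section 12.4]{em}, any smooth isotopy of $L$ can be $C^0$-approximated by an isotropic isotopy starting at $L$. The latter extends to an ambient contact isotopy \cite[Theorem 2.6.2]{geiges}. Apply this to the isotopy $[\zeta,(1-\sigma)\bar\zeta,0]$, which ends at the core. It moves a neighbourhood of $L$ into $U_{p,q}(R')$ with degree one.
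\end{proof}

We now return to $V$. The construction of \cite{ekp} squeezes $\wB(R_1)$ into itself within $\wB(R_3)$ when $1/R_1-1/R_3>1$. Fraser \cite[Section 4]{fraser} derived a lower bound for the room from Theorem~\ref{thm:known}, and asked about the gap between the two. Her bound is the sharp one. We put $\wB(\infty)=V$.

\begin{thm}\label{thm:room}
Let $n\geq2$ and $0<R_2\leq R_1<R_3\leq\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] A contact isotopy compactly supported in $\wB(R_3)$ squeezes $\wB(R_1)$ into $\wB(R_2)$.
\item[(ii)] A contactomorphism compactly supported in $\wB(R_3)$ does so.
\item[(iii)] There is an integer $b$ with $1/R_3<b<1/R_1$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\alpha=\lambda/\pi$ on the unit sphere $S^{2n-1}$, and let $X=S^{2n-1}\times S^1\times\R$ with contact form $\alpha+x\,dt$. The coordinate $x=1/\pi|z|^2$ identifies the complement of the core of $V$ with $\{x>0\}$. We use two kinds of contactomorphisms of $X$, both of which come from the loop construction of \cite{ekp}. For an orthogonal projection $P$ of $\C^n$ onto a complex subspace and for $m\in\Z$, put
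$$\Gamma_{P,m}(z,t,x)=\big(e^{-2\pi imtP}z,\ t,\ x+m|Pz|^2\big).$$
For a contactomorphism $\phi$ of $S^{2n-1}$ with $\phi^*\alpha=g\alpha$, put
$$\widehat\phi(z,t,x)=(\phi(z),t,g(z)x).$$

Clearly (i) implies (ii). That (ii) implies (iii) is the argument of \cite{fraser}, which we recall. Let $b=\lfloor1/R_3\rfloor$. The map $\Gamma_{\id,b}$ extends over the core to the contactomorphism
$$V\to\wB(1/b),\qquad (z,t)\mapsto\big(e^{-2\pi ibt}z/\sqrt{1+b\pi|z|^2},\ t\big).$$
Conjugating by it, we obtain a compactly supported contactomorphism of $V$ which squeezes $\wB(R)$ into itself, where $1/R=1/R_1-b$. By Theorem~\ref{thm:known}, $R<1$. So $1/R_3<b+1<1/R_1$.

Now assume (iii). It suffices to move the hypersurface $\{x=1/R_1\}$ into $\{x>1/R_2\}$ by a contact isotopy of $X$ during which it stays in $\{x>1/R_3\}$. Indeed, by (E) we can then cut off the isotopy and extend it to $V$. The image of the closure of $\wB(R_1)$ is a compact set with boundary in $\wB(R_2)$, so it lies in $\wB(R_2)$.

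Conjugating by $\Gamma_{\id,b}$ shifts $x$ by $-b$. So our task is as follows: given $r,s,c>0$, move $\{x=s\}$ into $\{x>c\}$ within $\{x>-r\}$. Fix an integer $m>c$. The open set
$$O=\{z\in S^{2n-1}:\ m|z_1|^2<r,\ \ m(|z_2|^2-|z_1|^2)>c\}$$
contains the point $(0,1,0,\dots,0)$.

\emph{Step 1.} The complement of $O$ is a compact subset of a Darboux chart $\R^{2n-1}$. Contract it by a dilation of the chart, extend this by (E), and let $\phi_\sigma$ be the inverse isotopy. If the contraction is strong enough, the conformal factor of $\phi_1$ exceeds $(c+m)/s$ at every point which $\phi_1$ maps outside $O$. The isotopy $\widehat\phi_\sigma$ keeps the hypersurface in $\{x>0\}$. At its end, the hypersurface satisfies $x>c+m$ wherever $z\notin O$.

\emph{Step 2.} Let $P_\sigma$ be a path of projections onto complex lines, from the $z_1$-axis to the $z_2$-axis. Apply the isotopy $\Gamma_{P_\sigma,m}\circ\Gamma_{P_0,m}^{-1}$. The last coordinate of the image of $(z,t,x)$ is always at least $x-m|z_1|^2$. At $\sigma=1$ it equals $x+m(|z_2|^2-|z_1|^2)$. So points of the hypersurface with $z\notin O$ stay above the level $c$ throughout. Points with $z\in O$ stay above $-r$ and end above $c$.
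\end{proof}

\paragraph{Future work}
We expect Theorem~\ref{thm:strong} to hold for every Liouville fillable $Y$, and we ask whether it holds for every tight one. Our argument gives no obstruction to self-squeezing of $U_{p,q}(R)$ when $p\geq2$ and $R>q/p$, nor to self-squeezing of $\wB(R)$ with degree $|d|\geq2$ when $R>n$. It would be interesting to know whether $q/p$ is a second threshold between rigidity and flexibility.

\end{document}
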